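\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{{\sl Anderson--Bernoulli localization via relative singularity and controllability: Almost every exponentially decaying hopping, but not every one}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Anderson model on $\Z^d$ with a Bernoulli potential and exponentially decaying hopping of infinite range. Localization at the spectral edge was known only for a class of rational symbols in dimension one. We prove spectral and dynamical localization in every dimension under a deterministic controllability condition. The condition holds for almost every hopping, for many explicit ones, and for every hopping on $\Z$ at weak disorder. We also show that some condition is needed: in a nonempty open set of hoppings, a Baire generic one violates dynamical localization in every neighborhood of the edge. For perturbations of the Laplacian on $\Z$ we find the exact decay rate at which this begins. The main tool compares the influence of all unrevealed random parameters with that of a few located ones, however small both may be.
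\end{abstract}

\section{Introduction and the main localization results}

The theory of localization began with Anderson \cite{An}, whose model allows hopping between arbitrarily distant sites. When the potential has a regular distribution, localization follows from the multiscale analysis of Fr\"ohlich and Spencer \cite{FS}, see also von Dreifus and Klein \cite{vDK}, or from the fractional moment method of Aizenman and Molchanov \cite{AM}. Both methods accommodate long-range hopping, see \cite{AM} and Klein \cite{Kl}.

For a Bernoulli potential, resonances cannot be removed by averaging over a single site. Carmona et al.\ \cite{CKM} treated $\Z$ by transfer matrices. Bourgain and Kenig \cite{BK} proved localization at the spectral edge on $\R^d$ by combining Sperner's lemma with unique continuation, see also Germinet and Klein \cite{GK}. For nearest-neighbor hopping on $\Z^d$, the corresponding theorem is due to Ding and Smart \cite{DS} for $d=2$, to Li and Zhang \cite{LZ} for $d=3$, and recently to Li et al.\ \cite{LLZ} in general dimension. Imbrie \cite{Im} treated potentials with many values at large disorder.

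Much less is known when the potential is Bernoulli \emph{and} the hopping has infinite range. The closest work is that of Liu et al.\ \cite{LSZ}. They prove localization at the edge on $\Z$ for a class of hoppings with rational symbol, and they state the case of more general hopping as an open problem. The obstacle they identify is unique continuation. \emph{The purpose of this paper is to answer this problem for exponentially decaying hopping in every dimension: localization holds for almost every hopping, while dynamical localization is false for some.}

Our approach resembles an idea of Tong and Li \cite{TL} from KAM theory with irregular parameters. They measure the dependence of the perturbation on the parameters \emph{relative} to that of the frequency. An absolute bound on the degeneracy of the frequency, called controllability, is used separately and only afterwards. In our problem the parameters are the values of the potential, and the frequencies are the eigenvalues near a given energy. The response of an eigenvalue to a distant parameter is exponentially small, highly irregular, and dependent on all the other parameters. Nevertheless a relative estimate holds. We borrow their terminology, but use no theorem from \cite{TL}.

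We now describe the setting. Let $|x|$ be the sup-norm on $\Z^d$, $d\geq1$, let $B_r(x)=\{y:|y-x|\leq r\}$ and $B_r=B_r(0)$. We write $\|u\|$ for the $\ell^2$ norm and $\|u\|_S=\|\one_Su\|$. For $\mu>0$, let $\A_\mu$ be the Banach algebra, under convolution, of real even kernels with
\[
\|T\|_\mu=\sum_xe^{\mu|x|}|T(x)|<\infty .
\]
A kernel is identified with its convolution operator, and its symbol is $\hat T(k)=\sum_xT(x)e^{-ik\cdot x}$. Consider
\begin{equation}\label{model}
H=T+V\quad\text{on }\ell^2(\Z^d),\qquad V(x)=\lambda\xi_x,
\end{equation}
where $\lambda>0$, and the $\xi_x\in\{0,1\}$ are independent with $\PP(\xi_x=1)=p\in(0,1)$. Almost surely the spectrum of $H$ contains that of $T$, and its minimum is $E_-=E_-(T)=\min\hat T$. For an interval $I$, put
\[
\D_I(x,y)=\sup_{t\in\R}\big|\langle\delta_y,e^{-itH}\one_I(H)\delta_x\rangle\big|.
\]
Our assumptions are the following.

\begin{enumerate}[label=(H\arabic*)]
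\item\label{H1} [Decay Condition] $T\in\A_\mu$ for some $\mu>0$, and $\hat T$ is not constant.
\item\label{H2} [Controllability Condition] There is $\delta_0>0$ such that, for every $\sigma>0$ and all $r\geq r_0(\sigma)$,
\[
|u(0)|\leq \exp(r^{1+\sigma})\,\|(H-E)u\|
\]
whenever $\xi\in\{0,1\}^{\Z^d}$, $E\in[E_-,E_-+\delta_0]$, and $u$ is supported in $B_r\cup S$ for some $S\subset B_{r^2}$ with $|S|\leq\sqrt r$.
\end{enumerate}

Two comments explain how these assumptions are used.

\begin{enumerate}[label=(C\arabic*)]
\item Condition \ref{H2} is deterministic. It says that a very accurate approximate eigenfunction cannot be confined to a box and $\sqrt r$ further sites. A direct use of Sperner's lemma, as in \cite{DS,LZ}, needs more than $r^{d/2}$ sites where the eigenfunction is not too small.
\item Condition \ref{H2} does not say where these sites are. They are located by the relative singularity estimate, Lemma \ref{rel}. In contrast with \cite{TL}, that estimate is proved rather than assumed.
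\end{enumerate}

\begin{theorem}[Localization at the edge]\label{T1}
Assume \ref{H1} and \ref{H2}. There are $\delta,c>0$ such that the following hold for $I=[E_-,E_-+\delta]$.
\begin{enumerate}[label=(\roman*)]
\item Almost surely, the spectrum of $H$ in $I$ is pure point, and every eigenfunction with eigenvalue in $I$ is $O(e^{-c|x|})$.
\item For every $q>0$, $\EE\,\D_I(x,y)\leq C_q(1+|x-y|)^{-q}$.
\item Almost surely, for every $\varepsilon>0$, $\D_I(x,y)\leq C(\xi,\varepsilon)\,e^{|x|^\varepsilon-c|x-y|}$ for all $x,y$.
\end{enumerate}
\end{theorem}

\begin{remark}
The upper edge is covered by passing to $\lambda-H=-T+\lambda(1-\xi)$.
\end{remark}

The next two corollaries no longer contain \ref{H2} as an assumption.

\begin{corollary}[Almost every hopping]\label{C1}
Let $T_0\in\A_\mu$, $\mu'>\mu$ and $\varepsilon>0$ be arbitrary. Let $g(x)=g(-x)$ be uniform on $[-\varepsilon e^{-\mu'|x|},\varepsilon e^{-\mu'|x|}]$, independently for different pairs $\{x,-x\}$. For almost every $g$, the conclusions of Theorem \ref{T1} hold for $T=T_0+g$, all $\lambda>0$ and all $p\in(0,1)$.
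\end{corollary}

Thus localization is prevalent in $\A_\mu$ in the sense of Hunt et al.\ \cite{HSY}. Note that each $T_0+g$ is a fixed, translation invariant hopping.

\begin{corollary}[Explicit hoppings]\label{C2}
The conclusions of Theorem \ref{T1} hold for all $p\in(0,1)$ in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item $d=1$, $T$ is any kernel satisfying \ref{H1}, and $0<\lambda<\lambda_0(T)$.
\item $d$ and $\lambda$ are arbitrary, and $T(x)=-e^{-a\sum_jx_j^2}$ or $T(x)=-e^{-a\sum_j|x_j|}$ with $a>0$.
\item $d$ and $\lambda$ are arbitrary, $T_0$ is a finitely supported kernel satisfying \ref{H1}, $\mu\geq\mu_1(T_0,\lambda)$, and $T$ is close enough to $T_0$ in $\A_\mu$.
\end{enumerate}
\end{corollary}

The words ``almost every'' cannot be replaced by ``every''. Let
\[
\mathcal U_{\mu,\lambda}=\{T\in\A_\mu:\ T+\lambda-E_-(T)\text{ is invertible in }\A_\mu\}.
\]
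This set is open and contains the ball $2\|T\|_\mu<\lambda$. It also contains any given exponentially decaying kernel once $\mu$ is small, because $1/(\hat T+\lambda-E_-)$ is analytic.

\begin{theorem}[Generic failure of dynamical localization]\label{T2}
Fix $d,\mu,\lambda,p$, and positive functions $w,h$ on $[0,\infty)$ with $h(s)\to0$ as $s\to\infty$. For all $T$ in a dense $G_\delta$ subset of $\mathcal U_{\mu,\lambda}$, and for every $I=[E_-,E_-+\delta]$ with $\delta>0$,
\begin{equation}\label{fail}
\sup_y\frac{\EE\,\D_I(0,y)}{h(|y|)}=\infty,\qquad\text{and}\qquad
\sup_{x,y}\frac{\D_I(x,y)}{w(|x|)\,h(|x-y|)}=\infty\quad\text{almost surely}.
\end{equation}
\end{theorem}

\begin{remark}
With $h(s)=1/\log(2+s)$ we obtain $\EE\sup_t\||x|^se^{-itH}\one_I(H)\delta_0\|=\infty$ for every $s>0$. This happens even for $d=1$ and for arbitrarily large $\lambda$.
\end{remark}

\begin{corollary}[Sharp decay threshold]\label{C3}
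Let $d=1$, let $-\Delta$ have symbol $2-2\cos k$, and define $\mu_*>0$ by $\cosh\mu_*=1+\lambda/2$. If $\mu>\mu_*$, the conclusions of Theorem \ref{T1} hold for all $T$ near $-\Delta$ in $\A_\mu$. If $\mu<\mu_*$, then \eqref{fail} holds for a generic $T$ near $-\Delta$ in $\A_\mu$.
\end{corollary}

Several ideas in the proof come from earlier work. Monotonicity is used against Bernoulli resonances as in \cite{BK}, but in place of Sperner's lemma we use the decision tree argument of O'Donnell and Servedio \cite{OS}. An adaptive revealing of the potential also appears in \cite{LLZ}. Gaining a factor of probability in each of many intermediate annuli goes back to \cite{Im}, see also \cite{LSZh}. The initial estimate is an uncertainty principle in the spirit of Klopp \cite{Klo}, and Lemma \ref{thomas} uses the complex quasi-momentum of Thomas \cite{Th}.

The paper proceeds as follows. Section \ref{S2} proves Theorem \ref{T2} and gives two criteria for \ref{H2}. Section \ref{S3} carries out one step of the multiscale analysis. Section \ref{S4} iterates this step and proves Theorem \ref{T1} and the corollaries.

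\section{Counterexamples, applicability and further comments}\label{S2}

\subsection{Counterexamples in the absence of the Controllability Condition}

We first change the hopping slightly so that one pattern of the potential carries a finitely supported eigenfunction. Its eigenvalue ignores all other parameters, so any two copies of the pattern are exactly resonant. A second small change then couples copies that are far apart.

\subsubsection{Finitely supported eigenfunctions near the edge}

\begin{lemma}\label{compact}
Let $T\in\mathcal U_{\mu,\lambda}$ and $\beta>0$. There are $T'\in\mathcal U_{\mu,\lambda}$ with $\|T'-T\|_\mu<\beta$, a number $E<E_-(T)+\beta$, a box $B_a$ and a finitely supported real unit vector $\psi$ such that
\[
(T'+\lambda-\lambda\one_{B_a})\psi=E\psi .
\]
\end{lemma}

\begin{proof}
Let $E$ be the bottom of the spectrum of $T+\lambda-\lambda\one_{B_a}$. It tends to $E_-$ as $a\to\infty$, while the essential spectrum begins at $E_-+\lambda$. Fix $a$ so large that $E<E_-+\beta$, that $E$ has a real eigenfunction $u$, and that $Q=(T+\lambda-E)^{-1}$ exists in $\A_\mu$. Put $\phi=\one_{B_a}u$. Then $u=\lambda Q\phi$, so $\phi\neq0$.

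The truncated kernels $Q_j(x)=Q(x)\one_{B_j}(x)$ converge to $Q$ in $\A_\mu$. Hence $T_j=Q_j^{-1}-\lambda+E$ exists for large $j$ and converges to $T$. For $j\geq2a$, the finitely supported function $\psi=\lambda Q_j\phi$ equals $\phi$ on $B_a$. Therefore $(T_j+\lambda-E)\psi=\lambda\phi=\lambda\one_{B_a}\psi$. Take $T'=T_j$ with $j$ large, and normalize $\psi$.
\end{proof}

\subsubsection{Proof of Theorem \ref{T2}}

For $N\geq1$, consider the $T\in\mathcal U_{\mu,\lambda}$ with the following property: for every $\delta\geq1/N$, the first supremum in \eqref{fail} exceeds $N$, and the second exceeds $N$ with probability at least $1-1/N$. By Baire's theorem it suffices to show that this set has dense interior.

Apply Lemma \ref{compact} to a given $T$, with $\beta<1/(4N)$ as small as we like. Let $\psi$ be supported in $B_b$, and write $\psi_x=\psi(\cdot-x)$. Call $x$ \emph{marked} if $\xi_{x+z}=1-\one_{B_a}(z)$ for all $z\in B_b$. This event has some probability $\rho>0$. For $v\in\Z^d$ with $|v|>2b$ and small $\varepsilon>0$, let $H=T''+V$, where $T''$ is any kernel in the open ball
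\begin{equation}\label{ball}
\|T''-T'-\varepsilon(\delta_v+\delta_{-v})\|_\mu<\varepsilon/4 .
\end{equation}
Put $A=(H-E)/(8\varepsilon)$. If $x$ is marked, then $\|8A\psi_x-\psi_{x+v}-\psi_{x-v}\|\leq1/4$. So if $x$ and $x+v$ are both marked,
\[
\|A\psi_x\|\leq\tfrac14,\qquad\|A\psi_{x+v}\|\leq\tfrac14,\qquad\langle\psi_{x+v},A\psi_x\rangle\geq\tfrac3{32}.
\]
Fix a smooth $f$ supported in $[-2,2]$ with $|f(s)-s|\leq s^2$ on $\R$. By the spectral theorem,
\[
|\langle\psi_{x+v},f(A)\psi_x\rangle|\geq\tfrac3{32}-\|A\psi_x\|\,\|A\psi_{x+v}\|\geq\tfrac1{32}.
\]
If $\varepsilon$ is small, depending on $v$, then $E+16\varepsilon<E_-(T'')+1/N$, and so $f(A)=f(A)\one_I(H)$. Writing $f$ as a Fourier integral gives
\[
\sup_t|\langle\psi_{x+v},e^{-itH}\one_I(H)\psi_x\rangle|\geq c_0
\]
with an absolute constant $c_0>0$. Thus, whenever $x$ and $x+v$ are marked,
\begin{equation}\label{tunnel}
\D_I(x',y')\geq c_0|B_b|^{-1}\quad\text{for some }x'\in B_b(x),\ y'\in B_b(x+v).
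\end{equation}

By translation invariance, $\EE\,\D_I(0,y)\geq c_0\rho^2|B_b|^{-3}$ for some $y\in B_{2b}(v)$. Next fix points $x_1,\dots,x_n$ at mutual distances greater than $2b$, with $(1-\rho^2)^n\leq1/N$. For all large $|v|$, independence shows that \eqref{tunnel} holds at some $x_j$ with probability at least $1-1/N$. The quantities $b,\rho,x_j$ do not depend on $v$. Since $h\to0$, the required property holds on the whole ball \eqref{ball} if we take first $|v|$ large and then $\varepsilon$ small. For small $\varepsilon$ this ball lies in $\mathcal U_{\mu,\lambda}$, within distance $2\beta$ of $T$. \qed

\subsection{Applicability to explicit hoppings}

\begin{lemma}\label{thomas}
Assume \ref{H1}. Suppose that there are $\zeta\in\R^d\setminus\{0\}$ and real even kernels $P,Q$ with $P=Q*T$ and $\sum_x(|P(x)|+|Q(x)|)e^{|\zeta\cdot x|}<\infty$, such that
\begin{equation}\label{circle}
\big|\hat P+(\tfrac\lambda2-E_-)\hat Q\big|\neq\tfrac\lambda2|\hat Q|\quad\text{everywhere on }\R^d+i\zeta .
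\end{equation}
Then \ref{H2} holds.
\end{lemma}

\begin{proof}
Write $A=Q(H-E)=M+QU$, where $M=P+(\lambda/2-E)Q$ and $U=V-\lambda/2$. The operator $2U/\lambda$ is unitary. Conjugation by $e^{\zeta\cdot x}$ fixes $U$ and moves the symbols of $M,Q$ to $\R^d+i\zeta$. By connectedness and compactness, one of the two strict inequalities in \eqref{circle} holds uniformly there, also with $E_-$ replaced by a nearby $E$. Factor out $M$ if the left side is larger, and $Q$ otherwise. By evenness the same applies to $-\zeta$. We obtain
\begin{equation}\label{carl}
\|e^{\pm\zeta\cdot x}u\|\leq C\|e^{\pm\zeta\cdot x}Au\|
\end{equation}
for finitely supported $u$, uniformly in $\xi$ and in $E$ near $E_-$.

Suppose that $u$ vanishes on a slab $|\zeta\cdot x-t|\leq a$. Let $u_-$ and $u_+$ be its parts in $\zeta\cdot x<t$ and $\zeta\cdot x>t$, and put $\chi=e^{-|\zeta\cdot x-t|}$. Apply \eqref{carl} to $u_-$ with the weight $e^{\zeta\cdot x-t}$. On $\zeta\cdot x\leq t$ write $Au_-=Au-Au_+$. The term $Au_+$ on this half-space, and the term $Au_-$ on the other one, involve only jumps $z$ with $|\zeta\cdot z|\geq a$. Young's inequality gives
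\[
\|\chi u_-\|\leq C\|\chi Au\|+C\|\chi u\|\sum_{|\zeta\cdot z|\geq a}(|P(z)|+|Q(z)|)e^{|\zeta\cdot z|}.
\]
The same bound holds for $u_+$. For a large fixed $a$ we conclude that $\|\chi u\|\leq C\|(H-E)u\|$.

If $|S|\leq\sqrt r$, some such slab with $0\leq t\leq Cr$ misses $B_r\cup S$. Hence $|u(0)|\leq Ce^{Cr}\|(H-E)u\|$ for $u$ supported in $B_r\cup S$.
\end{proof}

\subsection{Applicability to almost every hopping}

We use the following inequality of Dobrowolski and Smyth \cite{DoS}. If $f$ is a complex trigonometric polynomial of one variable with at most $n$ nonzero coefficients $c_j$, then the mean of $\log|f|$ is at least $\log\max_j|c_j|-n\log2$.

\begin{lemma}\label{ae}
Let $T=T_0+g$ be as in Corollary \ref{C1}. There is $C_*$ such that, for almost every $g$ and all large $r$,
\[
\|Tu\|_{F^c}\geq e^{-C_*r}\|u\|
\]
for every $F=B_r\cup S$ with $S\subset B_{r^2}$, $|S|\leq\sqrt r$, and every $u$ supported in $F$.
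\end{lemma}

\begin{proof}
It suffices to consider real $u$ and integer $r$. Put $B=B_{20r}$, so that $|F|\leq|B|/16$ for large $r$. Fix $F$ and a unit vector $u$ supported in $F$.

Each coordinate takes at most $3r$ values on $F$. Applying the quoted inequality in one variable after another, we see that the mean of $\log|\hat u|$ is at least $-Cr$. Also $\log|\hat u|\leq r$. So for a suitable constant $C_1$, the set $Z=\{|\hat u|<e^{-C_1r}\}$ has normalized measure at most $1/16$.

The compression to $\ell^2(B)$ of the Fourier multiplier $\one_Z$ has trace at most $|B|/16$. It therefore has at most $|B|/8$ eigenvalues above $1/2$. On the orthogonal complement of their eigenvectors,
\begin{equation}\label{conv}
\|f*u\|\geq 2^{-1/2}e^{-C_1r}\|f\|.
\end{equation}
Let $Y$ consist of the real even $f$ in this complement for which $f*u$ vanishes on $F$. Then $\dim Y\geq|B|/2-|B|/8-|F|\geq|B|/4$.

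Condition on $g$ outside $B$, and let $\eta=e^{-C_*r}$. By \eqref{conv}, the set of $g|_B$ with $\|Tu\|_{F^c}\leq2\eta$ meets every translate of $Y$ in a set of diameter at most $6e^{C_1r}\eta$. On the space of even functions, the law of $g|_B$ has density at most $e^{Cr|B|}$ and is supported in a ball of radius $C$. By Fubini's theorem,
\[
\PP\big(\|Tu\|_{F^c}\leq2\eta\big)\leq e^{Cr|B|}\eta^{|B|/4},
\]
with $C$ independent of $C_*$. The operator norm of $T$ is bounded uniformly in $g$. So it suffices to test a net of at most $(C/\eta)^{|B|/16}$ unit vectors for each of the at most $e^{r}$ sets $F$. For large $C_*$ the total probability is at most $e^{-r}$, and the Borel--Cantelli lemma applies.
\end{proof}

\subsection{Further comments}

Theorem \ref{T2} disproves conclusions (ii) and (iii) of Theorem \ref{T1} for general hopping. It does not disprove (i), and we do not decide the spectral type for the exceptional kernels. Lemma \ref{compact} also shows that, for a dense subset of $\mathcal U_{\mu,\lambda}$, the integrated density of states has a jump within any prescribed distance of the edge. Hence no Wegner estimate can be uniform on an open subset of $\mathcal U_{\mu,\lambda}$.

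\section{The multiscale step}\label{S3}

Assume \ref{H1} and \ref{H2}. Fix $E\in[E_-,E_-+\delta_0]$ and write $\HH=H-E$. Constants may depend on $d,T,\mu,\lambda,p$, but not on $E$.

A site $x$ is \emph{$(\ell,m)$-good} if every bounded $u:\Z^d\to\mathbb C$ satisfies
\begin{equation}\label{good}
|u(x)|\leq e^\ell\max_{B_\ell(x)}|\HH u|+\tfrac12\sup_ye^{-m|y-x|}|u(y)|.
\end{equation}
Otherwise it is \emph{$(\ell,m)$-bad}. This depends only on $\xi$ in $B_\ell(x)$. We write $\mathsf p(\ell,m)$ for the probability that a given site is bad.

\subsection{Description of the $0$-th step}

\begin{lemma}\label{init}
Let $q>0$, $m_0=2\exp(-\sqrt{\log L_0})$ and $\delta=\sqrt{m_0}$. If $L_0$ is large, then $\mathsf p(L_0,m_0)\leq L_0^{-q}$ for all $E\in[E_-,E_-+\delta]$.
\end{lemma}

\begin{proof}
Let $B=B_{L_0}$ and $Z=\{\hat T<E_-+128\delta/p^2\}$. Since $\hat T$ is analytic and not constant, the normalized measure $\omega$ of $Z$ is at most $C\delta^c$ for some $c>0$. Let $\Pi$ be the compression to $\ell^2(B)$ of the Fourier multiplier $\one_Z$, and put $a_x=\Pi\delta_x$. Then
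\[
X:=\Pi(\xi-p)\Pi=\sum_{x\in B}(\xi_x-p)a_xa_x^*,\qquad\|a_x\|^2\leq\omega,\qquad\sum_x(a_xa_x^*)^2\leq\omega .
\]
The matrix Hoeffding inequality \cite[Theorem 1.3]{Tr} states that independent centered self-adjoint $n\times n$ matrices with $X_j^2\leq A_j^2$, for deterministic $A_j$, satisfy
\[
\PP\Big(\big\|\textstyle\sum_jX_j\big\|\geq t\Big)\leq2n\exp\Big(-t^2\big/\big(8\|\textstyle\sum_jA_j^2\|\big)\Big).
\]
Hence $\|X\|\leq p/2$ except with probability $2|B|e^{-p^2/(32\omega)}\leq L_0^{-q}$.

On this event the compression $H_B$ is at least $E_-+2\delta$. Indeed, let $u\in\ell^2(B)$ be a unit vector with $\langle u,(H-E_-)u\rangle<2\delta$. Then $\|u-\Pi u\|\leq p/8$, so $\langle u,\xi u\rangle\geq p-\|X\|-p/4\geq p/4$. This gives $\lambda p/4<2\delta$, which is false for large $L_0$.

Conjugation by $e^{2m_0|x|}$ changes $H_B$ by at most $Cm_0\leq\delta/2$ in norm. Therefore $|(H_B-E)^{-1}(0,x)|\leq2\delta^{-1}e^{-2m_0|x|}$. For bounded $u$ we have $\one_Bu=(H_B-E)^{-1}\one_B(\HH u-T\one_{B^c}u)$, and so
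\[
|u(0)|\leq2\delta^{-1}|B|\Big(\max_B|\HH u|+\|T\|_\mu e^{-m_0L_0}\sup_ye^{-m_0|y|}|u(y)|\Big).
\]
This implies \eqref{good}.
\end{proof}

\subsection{The induction from the $\nu$-th step}

\subsubsection{Description of the $\nu$-th step}

We write $\ell$ and $m$ for the present scale and decay rate, and $L=\ell^{200d}$ for the next scale. The induction hypothesis is
\begin{equation}\label{IH}
\exp(-\sqrt{\log\ell})\leq m\leq\min\{1,\mu\},\qquad\mathsf p(\ell,m)\leq L^{-10d}.
\end{equation}
``Good'' and ``bad'' now refer to $(\ell,m)$. Fix $q>0$ and set
\[
J=\lceil q\rceil,\qquad N=100(J+2d),\qquad\sigma=\frac1{12N},\qquad n=\ell^{d+1},\qquad w=\ell^2 .
\]
Throughout, $\ell$ is large depending on $q$. Note that $m^{-1}=\ell^{o(1)}$. Our goal is the following.

\begin{lemma}\label{step}
For every $q>0$ there is $\ell_q$ such that \eqref{IH} and $\ell\geq\ell_q$ imply $\mathsf p(L,m-L^{-1/4})\leq L^{-q}$.
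\end{lemma}

\subsubsection{Truncation}

\begin{lemma}\label{trunc}
Let $u$ be bounded.
\begin{enumerate}[label=(\alph*)]
\item If all sites of $D$ are good and $|\HH u|\leq f$ within distance $\ell$ of $D$, then for every $x$,
\[
|u(x)|\leq2e^\ell f+\sup_{y\notin D}e^{-m|y-x|}|u(y)|.
\]
\item Suppose that all $y$ with $s\leq|y-x|\leq s+4b$ are good, and $|\HH u|\leq f$ on $B_{s+4b+\ell}(x)$. Put $\Lambda=B_{s+2b}(x)$. Then
\[
\|\HH(\one_\Lambda u)\|\leq C|\Lambda|(e^\ell f+e^{-mb}M),\qquad M=\sup_ye^{-m(|y-x|-s-4b)_+}|u(y)|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $M_0=\sup_ye^{-m|y-x|}|u(y)|$. By \eqref{good}, each term with $y\in D$ is at most $e^\ell f+M_0/2$. So either $M_0\leq2e^\ell f$, or $M_0$ equals the supremum over $y\notin D$.

(b) We have $\HH(\one_\Lambda u)=\one_\Lambda\HH u-\one_\Lambda T\one_{\Lambda^c}u+\one_{\Lambda^c}T\one_\Lambda u$. For $y\in\Lambda$ and $y'\notin\Lambda$, each of $|u(y)|$ and $|u(y')|$ is at most
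\[
2e^\ell f+e^{-mb}Me^{m|y-y'|}.
\]
If the distance of the point from $x$ lies in $[s+b,s+3b]$, this follows from (a). Otherwise it follows from the definition of $M$. Multiply by $|T(y-y')|$ and sum, using $m\leq\mu$. This bounds the $\ell^1$ norm, and hence the $\ell^2$ norm.
\end{proof}

\subsubsection{The damped resolvent in one annulus}\label{setup}

Let $r_j=L^{1/4+j\sigma}$ for $0\leq j\leq N$, so that $r_N=L^{1/3}$. Fix $j<N$ and put
\[
r=r_j,\qquad R=r_{j+1},\qquad\eta_0=e^{-mR/20},\qquad\Omega=\{3r<|x|\leq R/4\},\qquad O=\{|x|>R/2\}.
\]
Since $R=rL^\sigma$ and $r^\sigma\leq L^{\sigma/3}$,
\begin{equation}\label{sizes}
w=o(r),\qquad R\leq r^2,\qquad(3r)^{1+\sigma}=o(|\log\eta_0|).
\end{equation}

Call $\xi$ \emph{regular} if there is no bad site with $2r<|x|\leq R/2$. Call it \emph{admissible} if it is regular and remains so after any one parameter in $\Omega$ is changed. These events are independent of $\xi|_{B_r}$. Changing one parameter changes probabilities by a bounded factor, so \eqref{IH} gives
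\begin{equation}\label{adm}
\PP(\xi\text{ is not admissible})\leq CR^{2d}L^{-10d}\leq L^{-9d}.
\end{equation}
A \emph{quasi-mode} is a function $v$ supported in $B_{R/4}$ with
\[
|v(0)|=\|v\|_\infty=1,\qquad\|\HH v\|\leq\eta_0 .
\]
In particular $\|v\|\leq R^{d/2}$. We shall show that quasi-modes are unlikely.

Fix $\xi$ outside $\Omega$. This determines the set $K$ of bad sites in $B_{2r}$. Until the end of Section \ref{removal} we assume $|K|\leq n$. For $\im z>0$ define
\[
G_z=(\HH-i\eta_0-i\one_O-z\one_K)^{-1},\qquad G=G_i .
\]
These operators exist for every bounded real potential. Their kernels are symmetric, and
\begin{equation}\label{ward}
\im\langle f,G_zf\rangle=\eta_0\|G_zf\|^2+\|G_zf\|_O^2+\im z\,\|G_zf\|_K^2 .
\end{equation}

\begin{lemma}\label{green}
If $\xi$ is regular and $y\in\Omega$, then
\[
\|G\|\leq e^{3\ell},\qquad\|G\delta_y\|_{B_w(y)^c}\leq e^{-20\ell},\qquad\im G(y,y)\leq e^{-20\ell}.
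\]
\end{lemma}

\begin{proof}
Let $\|f\|=1$ and $u=Gf$. By \eqref{ward}, $\|u\|_{K\cup O}\leq\|u\|^{1/2}$ and $\|\HH u\|\leq1+2\|u\|^{1/2}$. All sites outside $K\cup O$ are good, so Lemma \ref{trunc}(a) gives $\|u\|_\infty\leq Ce^\ell(1+\|u\|^{1/2})$. Since $\|u\|\leq CR^{d/2}\|u\|_\infty+\|u\|_O$, we get $\|u\|\leq CR^de^{2\ell}\leq e^{3\ell}$.

The box $B_w(y)$ misses $K\cup O$. If $f$ vanishes on it, then $\HH u=i\eta_0u$ there. Lemma \ref{trunc}(a) with $D=B_{w/2}(y)$ gives
\[
|u(y)|\leq(2e^\ell\eta_0+e^{-mw/2})e^{3\ell}\leq e^{-20\ell}.
\]
By duality and symmetry this is the second bound. The third follows from the first two and \eqref{ward}.
\end{proof}

\subsubsection{Relative singularity}

The next lemma is the central one. Part (a) is homogeneous in $u$, so it holds however small $u$ is on the unrevealed sites. Controllability enters only in part (b).

\begin{lemma}\label{rel}
Let $S\subset\Omega$ with $|S|\leq\sqrt r$, and put $U=\Omega\setminus S$. For every prescription of $\xi|_S$ there is a nonempty set $D\subset U$ with $|D|\leq n(2w+1)^d$, such that the following hold for every admissible $\xi$ with these values on $S$.
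\begin{enumerate}[label=(\alph*)]
\item If $u=Gf$ with $f$ supported in $K$, then $\|u\|_U\leq e^{7\ell}\max_D|u|$.
\item Every quasi-mode $v$ satisfies $\max_D|v|\geq\eta_0^{1/10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If there is no admissible extension, let $D$ be any single site of $U$. Otherwise fix one, $\xi'$, with potential $V'$ and resolvent $G'$. The restrictions to $U$ of the functions $u'=G'f$, with $f$ supported in $K$, form a space of dimension at most $n$. Take a basis of this space and a set $Y\subset U$ of sites on which its determinant has maximal modulus. If the space is trivial, let $Y$ be any single site. Then $|Y|\leq n$, and Cramer's rule gives $\max_U|u'|\leq n\max_Y|u'|$ for all such $u'$. Define
\[
D=U\cap\bigcup_{y\in Y}B_w(y).
\]

(a) The difference $V-V'$ is supported in $U$, and
\[
u=u'+G(V'-V)u',\qquad u'=u+G'(V-V')u .
\]
By Lemma \ref{green}, the first identity gives $\|u\|_U\leq Ce^{3\ell}\|u'\|_U$. For $y\in Y$ the second gives $|u'(y)|\leq Ce^{3\ell}\|u\|_D+Ce^{-20\ell}\|u\|_U$. Hence
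\[
\|u\|_U\leq CnR^{d/2}\big(e^{6\ell}\|u\|_D+e^{-17\ell}\|u\|_U\big).
\]
Since $n$, $R$ and $|D|$ are bounded by powers of $\ell$, (a) follows.

(b) The function $v-\one_Uv$ is supported in $B_{3r}\cup S$. By \ref{H2},
\[
1\leq\exp\big((3r)^{1+\sigma}\big)(\eta_0+C\|v\|_U).
\]
By \eqref{sizes}, $\|v\|_U\geq\eta_0^{1/20}$. Let $u=G(-i\one_Kv)$. Then $v-u=G(\HH v-i\eta_0v)$ has norm at most $\eta_0^{1/2}$. By (a),
\[
\max_D|v|\geq e^{-7\ell}(\eta_0^{1/20}-\eta_0^{1/2})-\eta_0^{1/2}\geq\eta_0^{1/10}.\qedhere
\]
\end{proof}

\subsubsection{The parameter translation}

For a function $\kappa$ of $\xi$, put $\nabla_y\kappa=\kappa|_{\xi_y=1}-\kappa|_{\xi_y=0}$. We construct a bounded phase which records the effect of translating one parameter from $0$ to $1$.

\begin{lemma}\label{phase}
There is a real function $\kappa$ of $\xi|_\Omega$ with $|\kappa|\leq\pi n/2$ and $|\nabla_y\kappa|\leq\pi$, and there are signs $s_y(\xi)=\pm1$, defined for admissible $\xi$ and $y\in\Omega$, such that:
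\begin{enumerate}[label=(\alph*)]
\item two admissible configurations that agree on $B_w(y)\setminus\{y\}$ have the same $s_y$;
\item $s_y\nabla_y\kappa\geq-e^{-\ell}$;
\item $s_y\nabla_y\kappa\geq\frac12-e^{-\ell}$ if $\xi$ has a quasi-mode with $|v(y)|\geq\eta_0^{1/10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the rank one resolvent formula,
\begin{equation}\label{g}
g_y(z):=1+\lambda G_z(y,y)|_{\xi_y=0}=\big(1-\lambda G_z(y,y)|_{\xi_y=1}\big)^{-1}.
\end{equation}
By \eqref{ward}, $g_y$ is a holomorphic map of the upper half-plane to itself. Let $\theta_y(\eta)=\arg g_y(i\eta)\in(0,\pi)$. A bar will denote the average over $\eta\in[\eta_0,1]$ with respect to the probability measure $d\eta/(\eta|\log\eta_0|)$.

The matrix $M_\eta=1-i(1-\eta)\one_KG_{i\eta}\one_K$ on $\ell^2(K)$ has real part at least $1$, for every bounded real potential. Let $\kappa_\eta$ be minus the sum of the principal arguments of its eigenvalues. Then $|\kappa_\eta|\leq\pi n/2$, and $\kappa_\eta=-\im\log\det M_\eta$ is smooth in $V(y)$. The resolvent identity gives
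\[
\frac{\partial\log\det M_\eta}{\partial V(y)}
=i(1-\eta)\big(G_{i\eta}\one_KM_\eta^{-1}\one_KG_{i\eta}\big)(y,y)=G(y,y)-G_{i\eta}(y,y).
\]
The integral of $G_{i\eta}(y,y)$ over $V(y)\in[0,\lambda]$ is $\log g_y(i\eta)$. So the function $\kappa=\overline{\kappa_\eta}$ satisfies
\begin{equation}\label{grad}
\nabla_y\kappa=\overline{\theta_y}-\theta_y(1).
\end{equation}
In particular $|\nabla_y\kappa|\leq\pi$.

Now let $\xi$ be admissible. Lemma \ref{green} applies with both values of $\xi_y$, so \eqref{g} gives
\begin{equation}\label{gi}
e^{-4\ell}\leq|g_y(i)|\leq e^{4\ell},\qquad\im g_y(i)\leq\lambda e^{-20\ell}.
\end{equation}
Let $s_y$ be the sign of $\operatorname{Re}g_y(i)$. For two configurations as in (a), the resolvent identity and Lemma \ref{green} show that the values of $g_y(i)$ differ by at most $\lambda^2e^{-40\ell}$. This proves (a). By \eqref{gi}, $\theta_y(1)$ is within $e^{-\ell}$ of $0$ if $s_y=1$, and of $\pi$ if $s_y=-1$. Since $\min\{\theta,\pi-\theta\}\geq\sin\theta$, \eqref{grad} yields
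\begin{equation}\label{sin}
s_y\nabla_y\kappa\geq\overline{\sin\theta_y}-e^{-\ell}.
\end{equation}
This proves (b).

For (c), note that $\|G_{i\eta_0}^{-1}v\|\leq3\eta_0R^{d/2}$. By symmetry of the kernel, $|v(y)|\leq3\eta_0R^{d/2}\|G_{i\eta_0}\delta_y\|$. Hence \eqref{ward} gives
\[
\lambda\im G_{i\eta_0}(y,y)\geq\frac{\lambda|v(y)|^2}{9R^d\eta_0}\geq\eta_0^{-3/4}.
\]
Whichever value $\xi_y$ has, \eqref{g} implies $\big|\log|g_y(i\eta_0)|\big|\geq\frac34|\log\eta_0|$. The Schwarz--Pick lemma says that $\eta|g_y'(i\eta)|\leq\im g_y(i\eta)$, and so $\eta\big|\partial_\eta\log|g_y(i\eta)|\big|\leq\sin\theta_y(\eta)$. Integrating and using \eqref{gi},
\[
\overline{\sin\theta_y}\geq\frac34-\frac{4\ell}{|\log\eta_0|}\geq\frac12 .
\]
Now (c) follows from \eqref{sin}.
\end{proof}

\subsubsection{Removal of resonances in one annulus}\label{removal}

\begin{lemma}\label{layer}
Let $\PP'$ be the probability with respect to $\xi|_\Omega$. Then
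\[
\PP'(\xi\text{ is admissible and has a quasi-mode})\leq CL^{-1/50}+L\,\PP'(\xi\text{ is not admissible}).
\]
\end{lemma}

\begin{proof}
We reveal parameters in $k=\lfloor L^{1/10}\rfloor$ rounds, starting from $S_0=\emptyset$. At the start of round $i$, the values $\xi|_{S_{i-1}}$ are known. The round has three stages.
\begin{enumerate}
\item Let $D_i$ be the set which Lemma \ref{rel} assigns to these values. Choose $y_i\in D_i$ uniformly, using independent auxiliary randomness.
\item Reveal $\xi$ on $(\Omega\cap B_w(y_i))\setminus\{y_i\}$. By Lemma \ref{phase}(a), all admissible extensions of the known values have the same sign $s_{y_i}$. Call it $t_i$. If there is no such extension, put $t_i=1$.
\item Reveal $\xi_{y_i}$, and put $S_i=S_{i-1}\cup(\Omega\cap B_w(y_i))$.
\end{enumerate}
Lemma \ref{rel} applies in every round, because $k(2w+1)^d\leq L^{1/8}\leq\sqrt r$.

The variables $t_i(\xi_{y_i}-p)$ are martingale differences, so their sum $X$ satisfies $\EE'X^2=kp(1-p)$. The event $\{y_i=y,\ t_i=t\}$ does not depend on $\xi_y$. Integrating over $\xi_y$ first, we obtain
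\begin{equation}\label{os}
p(1-p)\sum_{i=1}^k\EE'[t_i\nabla_{y_i}\kappa]=\EE'[\kappa X]\leq\frac{\pi n}2\sqrt{kp(1-p)}.
\end{equation}

If $\xi$ is admissible, then $t_i=s_{y_i}(\xi)$. If it also has a quasi-mode, then by Lemma \ref{rel}(b) the set $D_i$ contains a site to which Lemma \ref{phase}(c) applies. Given $\xi$ and the earlier choices, that site is chosen with probability at least $1/(n(2w+1)^d)$. So if $a$ is the probability to be estimated,
\[
\EE'[t_i\nabla_{y_i}\kappa]\geq\frac a{2n(2w+1)^d}-e^{-\ell}-\pi\,\PP'(\xi\text{ is not admissible}).
\]
Insert this in \eqref{os}. Since $n^2w^d=\ell^{4d+2}\leq L^{3/100}$ and $k^{-1/2}\leq2L^{-1/20}$, the lemma follows.
\end{proof}

\subsubsection{The estimate on resonances}

Call $x$ \emph{resonant} if some $u$ satisfies $|u(x)|=\|u\|_\infty=1$ and $\|\HH u\|_\infty\leq e^{-\sqrt L}$.

\begin{lemma}\label{wegner}
The probability that $x$ is resonant and $B_{L^{1/3}}(x)$ contains at most $n$ bad sites is at most $L^{-N/100}$.
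\end{lemma}

\begin{proof}
Take $x=0$. In the notation of Section \ref{setup}, let $A_j$ be the event that $|K|\leq n$ and that $\xi$ either is not regular or has a quasi-mode. It depends only on $\xi$ in $B_{r_{j+1}}$. Average Lemma \ref{layer} over the parameters outside $\Omega\cup B_{r_j}$ and use \eqref{adm}. This gives
\[
\PP\big(A_j\bigm|\xi|_{B_{r_j}}\big)\leq CL^{-1/50}+(L+1)L^{-9d}\leq L^{-1/100}.
\]
Hence $\PP(A_0\cap\dots\cap A_{N-1})\leq L^{-N/100}$.

The event in the lemma implies every $A_j$. Indeed, suppose that $\xi$ is regular and that $u$ makes $0$ resonant. Lemma \ref{trunc}(b) with $s=R/8$ and $b=R/16$ gives
\[
\|\HH(\one_{B_{R/4}}u)\|\leq CR^d\big(e^{\ell-\sqrt L}+e^{-mR/16}\big)\leq\eta_0 .
\]
So $\one_{B_{R/4}}u$ is a quasi-mode.
\end{proof}

\subsubsection{The estimate at the new scale}

\begin{proof}[Proof of Lemma \ref{step}]
Sites at mutual distances greater than $2\ell$ are bad independently. So by \eqref{IH} and Lemma \ref{wegner}, except with probability
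\[
\big((2L+1)^dL^{-10d}\big)^{J+1}+(2L+1)^dL^{-N/100}\leq L^{-q},
\]
the bad sites of $B_L$ are covered by $J$ boxes $B_{2\ell}(z_i)$, and no site of $B_{3L/4}$ is resonant. Here we used $J(4\ell+1)^d\leq n$. We show that $0$ is then $(L,m-L^{-1/4})$-good.

Let $u$ be bounded, $f=\max_{B_L}|\HH u|$, $b=L^{2/3}$ and $h=5(J+2)b$. Fix $x\in B_{L/2}$. Each box $B_{2\ell}(z_i)$ meets at most one of the annuli $s\leq|y-x|\leq s+4b$ with $s=5b,10b,\dots,5(J+1)b$. So one of them contains no bad site. Let $v=\one_\Lambda u$ be the corresponding truncation. The maximum of $|v|$ is attained at a nonresonant site, so $|u(x)|\leq\|v\|_\infty\leq e^{\sqrt L}\|\HH v\|$. Lemma \ref{trunc}(b) now gives
\begin{equation}\label{badsite}
|u(x)|\leq e^{2\sqrt L}f+\tfrac12\sup_ye^{-m(|y-x|-h)_+}|u(y)|.
\end{equation}

Let $\rho(y)$ be the length of $[0,|y|]\setminus\bigcup_i[|z_i|-2h,|z_i|+2h]$. This function is $1$-Lipschitz, vanishes at $0$, and satisfies $\rho(y)\geq|y|-4Jh$. For a bad $x\in B_L$ we also have $\rho(y)-\rho(x)\leq(|y-x|-h)_+$. Put $M=\sup e^{-m\rho}|u|$. Using \eqref{good} at good sites and \eqref{badsite} at bad ones, we get $e^{-m\rho}|u|\leq e^{2\sqrt L}f+M/2$ on $B_{L/2}$. Therefore
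\[
|u(0)|\leq M\leq2e^{2\sqrt L}f+\sup_{|y|>L/2}e^{4Jh-m|y|}|u(y)|.
\]
For $|y|>L/2$ we have $L^{-1/4}|y|\geq4Jh+\log2$. This proves \eqref{good} at the new scale.
\end{proof}

\section{Proof of the main localization results}\label{S4}

\subsection{Proof of Theorem \ref{T1}}

\subsubsection{The iteration lemma}

Let $m_0$ and $\delta$ be as in Lemma \ref{init}, let $I=[E_-,E_-+\delta]$, and define
\[
L_{\nu+1}=L_\nu^{200d},\qquad m_{\nu+1}=m_\nu-L_{\nu+1}^{-1/4},\qquad m_*=m_0/2 .
\]

\begin{lemma}\label{iter}
If $L_0$ is large, then for every $q>0$ and all $\nu\geq\nu(q)$, we have $\mathsf p(L_\nu,m_*)\leq L_\nu^{-q}$ for every $E\in I$.
\end{lemma}

\begin{proof}
For large $L_0$ we have $\delta\leq\delta_0$ and $\min\{1,\mu\}\geq m_\nu\geq m_*\geq\exp(-\sqrt{\log L_\nu})$. Lemmas \ref{init} and \ref{step} with $q=2000d^2$ show by induction that \eqref{IH} holds for every $(L_\nu,m_\nu)$. For any other $q$, Lemma \ref{step} then applies as soon as $L_\nu\geq\ell_q$. Finally, \eqref{good} remains true when $m$ is decreased.
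\end{proof}

\subsubsection{From one energy to all energies}

Put $\|u\|_{(x)}^2=\sum_ze^{-m_*|z-x|}|u(z)|^2$, and define
\[
\tau_{x,R}(E)=\sup\big\{|u(x)|^2:\ \|u\|_{(x)}\leq1,\ (H-E)u=0\text{ on }B_R(x)\big\}.
\]
This depends only on $\xi$ in $B_R(x)$. Let $\mathcal B_{x,R}=\{E\in I:\tau_{x,R}(E)\geq2e^{-m_*R/2}\}$.

For large $R$ choose $\nu$ with $2L_\nu\leq R<2L_{\nu+1}$. If all sites of $B_{R/2}(x)$ are $(L_\nu,m_*)$-good at $E$, then $\tau_{x,R}(E)\leq e^{-m_*R/2}$. To see this, apply Lemma \ref{trunc}(a) to $\one_{B_s}u$ and let $s\to\infty$. By Lemma \ref{iter}, for every $q$,
\begin{equation}\label{fixed}
\sup_{E\in I}\PP(E\in\mathcal B_{x,R})\leq C_qR^{-q}.
\end{equation}

By duality, $\tau_{x,R}(E)$ is the squared distance from $\delta_x$ to the span of the vectors $(H-E)\delta_z$, $z\in B_R(x)$, in the $\ell^2$ space with weight $e^{m_*|\cdot-x|}$. For $E\in I$ these vectors are linearly independent, since \ref{H2} and its translates exclude finitely supported eigenfunctions. Thus $\tau_{x,R}$ is a quotient of two Gram determinants. Both are polynomials in $E$ of degree at most $2|B_R|$, and the denominator does not vanish on $I$. Consequently $\mathcal B_{x,R}$ is a union of at most $2|B_R|+1$ closed intervals, possibly degenerate.

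If two such unions meet, then a left endpoint from one of them belongs to the other. For $R=|x-y|/3$, the sets $\mathcal B_{x,R}$ and $\mathcal B_{y,R}$ are independent. Condition on either one and apply \eqref{fixed} to its endpoints. For every $q$ we get
\begin{equation}\label{two}
\PP(\mathcal B_{x,R}\cap\mathcal B_{y,R}\neq\emptyset)\leq C_q|x-y|^{-q}.
\end{equation}

\subsubsection{Localization}

Let $\varrho_{xy}(A)=\langle\delta_x,\one_A(H)\delta_y\rangle$. Then $\D_I(x,y)\leq|\varrho_{xy}|(I)\leq1$. Fix $y$. By the spectral theorem, $d\varrho_{zy}(E)=u_E(z)\,d\varrho_{yy}(E)$, where $\int|u_E(z)|^2d\varrho_{yy}\leq1$. In particular $\int\|u_E\|_{(x)}^2\,d\varrho_{yy}\leq C$. The identity $\sum_{z'}H(z,z')\,d\varrho_{z'y}=E\,d\varrho_{zy}$ shows that $(H-E)u_E=0$ for $\varrho_{yy}$-almost every $E$. By the definition of $\tau_{x,R}$,
\[
|\varrho_{xy}|(I\setminus\mathcal B_{x,R})\leq\sqrt2\,e^{-m_*R/4}\int\|u_E\|_{(x)}\,d\varrho_{yy}\leq Ce^{-m_*R/4}.
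\]
The same holds with $x$ and $y$ exchanged. With $c=m_*/12$, \eqref{two} therefore gives
\[
\PP\big(\D_I(x,y)>Ce^{-c|x-y|}\big)\leq C_q(1+|x-y|)^{-q}.
\]
This proves (ii). For large $q$ these probabilities are summable over the pairs with $|x-y|\geq|x|^\varepsilon$. For the other pairs the bound in (iii) is trivial. So (iii) follows from the Borel--Cantelli lemma.

By (iii), each orbit $\{e^{-itH}\one_I(H)\delta_x:t\in\R\}$ is precompact in $\ell^2$. The RAGE theorem then shows that the spectrum in $I$ is pure point. Finally, by \eqref{two}, almost surely for every $x$ the sets $\mathcal B_{x,R}$ and $\mathcal B_{y,R}$, $R=|x-y|/3$, are disjoint for all but finitely many $y$. Let $u$ be a normalized eigenfunction with eigenvalue $E\in I$, and choose $x$ with $u(x)\neq0$. Then $\tau_{x,R}(E)\geq|u(x)|^2$, so $E\in\mathcal B_{x,R}$ for large $R$. Hence $E\notin\mathcal B_{y,R}$ for large $|y|$, which gives $|u(y)|\leq\sqrt2\,e^{-c|x-y|}$. This proves (i). \qed

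\subsection{Proof of Corollary \ref{C1}}

Almost surely $T_0+g$ satisfies \ref{H1}. If $u$ is supported in $F$, then $(H-E)u=Tu$ on $F^c$. So Lemma \ref{ae} gives \ref{H2} for all $\lambda$ at once, and Theorem \ref{T1} applies. \qed

\subsection{Proof of Corollary \ref{C2}}

We check \eqref{circle}. For $Q=\delta_0$ and $P=T$, it suffices that
\begin{equation}\label{big}
|\hat T-E_-|>\lambda\quad\text{on }\R^d+i\zeta .
\end{equation}

(a) The zeros of $\hat T-E_-$ in $|\im k|<\mu$ are isolated. Choose $\zeta\in(0,\mu)$ so that none lies on $\R+i\zeta$, and let $\lambda_0$ be the minimum of $|\hat T-E_-|$ on this line.

(b) For the Gaussian kernel, $\hat T$ has no real zero, by Poisson summation. For $\zeta=2aje_1$ with $j\in\mathbb N$, completing the square gives $|\hat T(k+i\zeta)|=e^{aj^2}|\hat T(k)|$. So \eqref{big} holds for large $j$. For the second kernel, take $\hat Q=\prod_j(\cosh a-\cos k_j)$ and $\hat P=-(\sinh a)^d$. Then $\hat P/\hat Q\to0$ uniformly on $\R^d+ite_1$ as $t\to\infty$. Since $E_-<0$, \eqref{circle} holds for large $t$.

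(c) Choose $\zeta_0$ with rationally independent coordinates. The function $\zeta_0\cdot x$ has a unique maximizer on the support of $T_0$, and the maximum is positive. Hence $|\hat T_0|\to\infty$ uniformly on $\R^d+it\zeta_0$ as $t\to\infty$. So $T_0$ satisfies \eqref{big} for some $\zeta=t\zeta_0$. If $\mu\geq\mu_1:=\sum_j|\zeta_j|$, then \eqref{big} is an open condition in $\A_\mu$.

In each case Lemma \ref{thomas} and Theorem \ref{T1} apply. \qed

\subsection{Proof of Corollary \ref{C3}}

The kernel of $(-\Delta+\lambda)^{-1}$ is $e^{-\mu_*|x|}/(2\sinh\mu_*)$. So for $\mu<\mu_*$ we have $-\Delta\in\mathcal U_{\mu,\lambda}$, and Theorem \ref{T2} applies.

For $\mu>\mu_*$, choose $\zeta\in(\mu_*,\mu)$ and put $a=2+\lambda/2$. For real $k$,
\[
|a-2\cos(k+i\zeta)|^2=4\cos^2k-4a\cosh\zeta\cos k+a^2+4\sinh^2\zeta .
\]
The right side decreases in $\cos k\in[-1,1]$. Hence $|a-2\cos(k+i\zeta)|\geq2\cosh\zeta-a>\lambda/2$. This is \eqref{circle} for $T=-\Delta$ and $Q=\delta_0$. It persists on a neighborhood of $-\Delta$ in $\A_\mu$, so Lemma \ref{thomas} and Theorem \ref{T1} apply there. \qed

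\end{document}
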